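\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\R{{\mathbb R}}
\def\A{{\mathcal A}}
\def\H{{\mathcal H}}
\def\O{{\mathcal O}}
\def\P{{\mathcal P}}
\def\X{{\mathcal X}}
\def\Y{{\mathcal Y}}
\def\p{{\mathfrak p}}
\def\s{{\sigma}}
\def\e{{\varepsilon}}
\def\bD{{\overline{\Delta}}}
\DeclareMathOperator{\Nrd}{Nrd}
\DeclareMathOperator{\Br}{Br}
\DeclareMathOperator{\Cl}{Cl}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\rk}{rk}
\DeclareMathOperator{\gen}{\mathbf{gen}}

\begin{document}
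\title[Maximal tori and good reduction]{Maximal Tori and Good Reduction of Classical Groups over Two-Dimensional Global Fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be the function field of a curve over a number field, or of a surface over a finite field of odd characteristic.
We prove that only finitely many classical groups of a given rank over $K$ have good reduction at a divisorial set of places of $K$.
(In type $A_n$ the characteristic must not divide $n+1$, and the trialitarian forms of $D_4$ are excluded.)
This establishes the finiteness conjecture of Chernousov, Rapinchuk and Rapinchuk for these groups and fields, with no restriction on the index of the underlying division algebra.

It follows that a classical group over $K$ is determined by its maximal $K$-tori up to finitely many possibilities.
\end{abstract}

\maketitle

\section{Introduction.}
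Let $G$ be an absolutely almost simple algebraic group over a field $K$.
A basic question is how much of $G$ can be recovered from the $K$-isomorphism classes of its maximal $K$-tori.
Garge \cite{Ga} treated split groups over finite, global and non-archimedean local fields.
For an arbitrary $G$ the ambiguity is measured by the \emph{genus} $\gen_K(G)$, the set of isomorphism classes of inner forms of $G$ with the same maximal tori as $G$.
The genus is finite over number fields (\cite{PR}), and it is conjectured to be finite over every finitely generated field of good characteristic (\cite[Conjecture 8.10]{RR}).

Chernousov, Rapinchuk and Rapinchuk \cite{CRR3} reduced this to a second conjecture.
A group has \emph{good reduction} at a discrete valuation $v$ if it extends to a reductive group scheme over the completed valuation ring.
A set of valuations of $K$ is \emph{divisorial} if it is the set of prime divisors of a normal scheme of finite type over $\Z$ with function field $K$.
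The conjecture says that only finitely many forms of $G$ have good reduction at all places of a divisorial set (\cite[Conjecture 5.7]{RR}).

We study it over the \emph{two-dimensional global fields}, that is, the function fields of curves over global fields.
By a \emph{classical group} over $K$ we mean an absolutely almost simple group of type $A_n$ (with $n+1$ invertible in $K$), $B_n$, $C_n$ or $D_n$, other than a trialitarian form of $D_4$.

\begin{thm}\label{thm:intro} $(${\bf Theorem \ref{thm:main}}$)$
Let $K$ be a two-dimensional global field of characteristic $\ne 2$ and let $V$ be a divisorial set of places of $K$.
Up to $K$-isomorphism, only finitely many classical groups of a given rank over $K$ have good reduction at all $v\in V$.
\end{thm}

Together with the results of \cite{CRR3}, this gives the following.

\begin{thm}\label{thm:genus}
Let $K$ and $V$ be as above and let $G$ be a classical group over $K$.
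\begin{enumerate}
\item[(i)] The genus $\gen_K(G)$ is finite.
\item[(ii)] If $G$ is adjoint, the map $H^1(K,G)\to\prod_{v\in V}H^1(K_v,G)$ has finite fibres.
\item[(iii)] Let $K$ have characteristic zero, and let $\Gamma\subset G(K)$ be a finitely generated Zariski-dense subgroup with trace field $K$. Then only finitely many classical groups $G'$ of the same rank have a finitely generated Zariski-dense subgroup of $G'(K)$ that is weakly commensurable to $\Gamma$.
\end{enumerate}
\end{thm}

Part (iii) is the eigenvalue rigidity conjecture \cite[Conjecture 6.1]{R1} for classical groups and trace fields of transcendence degree one.
Theorem \ref{thm:intro} also covers most isotropic exceptional groups (Corollary \ref{cor:exc}).

Finiteness cannot be improved to uniqueness in (i), as the example of \cite{Ga} shows.
Let $D$ be a division algebra of degree five over $\Q$, and let $D'$ be the division algebra in the class $2[D]$.
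The two algebras have the same splitting fields.
So over $\Q(t)$ the groups $SL_1(D)$ and $SL_1(D')$ have the same maximal tori, although they are not isomorphic.

Here is the plan of the proof.
A classical group comes from an algebra with involution $(A,\s)$, and the main point is that the unramified Witt group of $(A,\s)$ is finitely generated.
We prove this in section 4 by induction on the index of $A$, using an exact octagon of Witt groups.
The octagon does not preserve unramified classes exactly, and the defect lies in the higher cohomology of the Gersten--Witt complex.
The hardest part of that cohomology is a group of divisors modulo norms from the splitting fields of $A$.
Section 2 supplies such norms, and section 3 shows that the group is finite.
The theorems follow in section 5.

The conjecture on good reduction was known for inner forms of type $A_n$ over all finitely generated fields (\cite{CRR1}).
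Over two-dimensional global fields it was proved in \cite{CRR2} for spinor groups of quadratic forms, for hermitian forms over quadratic extensions and quaternion algebras, and for $G_2$; some forms of $F_4$ were added in \cite{CRR3}.
Recently I.~Rapinchuk \cite{R2} treated skew-hermitian forms over quaternion algebras in characteristic zero, and deduced that $\mathrm{Spin}_n(q)$ has finite genus for $n\ge 10$.
In all these results on algebras with involution the index is at most two.

Two ideas that we use are borrowed.
Induction along the octagon goes back to the proof of Serre's Conjecture II for classical groups by Bayer-Fluckiger and Parimala \cite{BP1}.
Splitting one symbol at a time is the method by which Merkurjev and Suslin \cite{MS} proved that reduced norms are surjective in cohomological dimension two.
We refer to \cite{EKM} and \cite{KMRT} for standard facts on quadratic forms and involutions.

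\section{Norm Lemmas.}
From now on $K$ is a two-dimensional global field of characteristic $\ne2$.
Fix a global field $k\subset K$ over which $K$ is separably generated of transcendence degree one, and let $C$ be the regular projective $k$-curve with function field $K$.
Finite extensions of $K$ are treated in the same way, over the same $k$.
For a place $w$ of $k$, put $C_w=C\otimes_kk_w$ and let $K_w$ be its ring of rational functions.
A \emph{point} of $C$ or $C_w$ is a closed point.
A point \emph{lifts} to a cover if some point above it has the same residue field.

Let $(A,\s)$ be a central simple $K$-algebra with involution, of degree $n$.
Its centre $Z$ is either $K$ or a quadratic \'etale $K$-algebra.
In this section and the next, $\s$ is orthogonal or unitary and the index of $A$ is a power of $2$.
A field $L\supset K$ \emph{splits} $A$ if $A\otimes_KL$ is a matrix algebra over $Z\otimes_KL$.
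Let $\Sigma=\Sigma(A)\subset K^\times$ be the group generated by the norms from all finite extensions that split $A$.
Purely inseparable extensions have odd degree, so separable extensions suffice here.

By Tsen's theorem there is a finite Galois extension $k'=k(\theta)$, without real places, such that $k'K$ splits $A$.
We take $\theta\ne0$, and write $m(t)$ for its minimal polynomial and $d$ for its degree.
A point of $C$ or $C_w$ is \emph{split} if the completion of the function field at that point splits $A$.
It is \emph{covered} if its residue field contains a copy of $k'$.
Covered points are split.
Given a covered point $\infty$ of $C$, we let $R$ be the ring of functions regular outside $\infty$.

We shall use three facts repeatedly.
\begin{enumerate}
\item[(F1)] The split points of $C_w$ form an open subset of $C(\overline{k_w})$, and so do the covered points.
Indeed, a split point lifts to an \'etale neighbourhood whose function field splits $A$, and by Hensel's lemma so do all nearby points.
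\item[(F2)] If all points of $C_w$ are split, then $K_w$ splits $A$ (\cite{Li}, \cite{Sa}; at infinite places, Witt and Tsen).
A point of $C$ is split if all points above it, at all places $w$, are split (Chebotarev and Brauer--Hasse--Noether).
\item[(F3)] Let $f'$ tend to a non-zero-divisor $f$ in a finite-dimensional subspace of $R\otimes k_w$.
Then $f'/f$ tends to $1$ uniformly outside any neighbourhood of $\infty$ and of the zeros of $f$.
\end{enumerate}
We call $A$ \emph{locally split} if $K_w$ splits it for every $w$.

\begin{lem}\label{lem:sym}
If $s\in A^\times$ is symmetric, then $\Nrd(s)\in\Sigma$.
\end{lem}

\begin{proof}
If the reduced characteristic polynomial of $s$ is separable, then $K[s]$ is a product of splitting fields and $\Nrd(s)$ is the norm of $s$.
This applies to both $\s(g)sg$ and $\s(g)g$ for a general $g\in A^\times$, and $\Nrd(s)$ is the quotient of their reduced norms.
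\end{proof}

\begin{lem}\label{lem:move}
Let $k_0$ be $k$ or $k_w$, and let $C_1$ be a finite cover of $\Spec(R\otimes k_0)$.
Let $\mathcal L$ be a line bundle on $C_1$, trivialized along a finite subscheme $D$.
Then $\mathcal L^{d}$ has a section which equals $1$ on $D$ and all of whose zeros lie over covered points.
\end{lem}

\begin{proof}
Consider the sections of $\mathcal L$ on the $k_0$-curve $C_1\otimes_kk'$ which equal $1$ above $D$ and have poles of large bounded order above $\infty$.
They form an affine space over $k_0$.
Vanishing at two distinct geometric points imposes two conditions, and the pairs of points with the same image in $C$ form a curve.
So a general section has no such pair of zeros.
Each of its zeros is then purely inseparable over its image, and that image is covered.
The norm of this section to $C_1$ is the section we want.
\end{proof}

For $x\in K^\times$, let $L_i=K(t_i)$ be the fields defined by the irreducible factors of
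$$m(t)+m(0)(x-1),$$
repeated according to multiplicity.
We call their curves the \emph{covers attached to $x$}.

\begin{lem}\label{lem:cover}
If $-t_i\in\Sigma(A_{L_i})$ for all $i$, then $x\in\Sigma(A)$.
There are numbers $\e_w>0$, equal to $1$ for almost all $w$, such that every point of an attached cover lying over a point of $C_w$ with $|x-1|_w<\e_w$ is covered.
Points lying over a point of $C$ with $x=1$ are also covered.
\end{lem}

\begin{proof}
We have $m(0)x=\prod N_{L_i/K}(-t_i)$, and $m(0)$ is a norm from $k'\otimes_kK$.
The rest follows from Krasner's lemma, and from Hensel's lemma when $m$ is integral and separable modulo $w$ and $m(0)$ is a unit.
\end{proof}

\begin{prop}\label{prop:ls}
If $A$ is locally split, then $\Sigma(A)=K^\times$.
\end{prop}

\begin{proof}
Suppose the statement holds in exponent $2$, and apply it to the multiple of $[A]$ of order $2$.
Then every element of $K^\times$ is a product of norms from fields over which $A$ has smaller exponent.
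By induction we may therefore assume that $A$ has exponent $2$.
Then $[A]$ is the restriction of a class in $\Br(K)[2]$; in the unitary case this holds because its corestriction is zero.
By Merkurjev's theorem that class is a sum of quaternion algebras $B_1,\dots,B_r$.
We enlarge $k'$ so that $k'K$ splits all of them.

Suppose first that every $B_i$ is locally split, and let $x\in K^\times$.
The map $H^3(K,\Z/2)\to\prod_wH^3(K_w,\Z/2)$ is injective (\cite{Ka}, \cite{J}), so $(B_1)\cup(x)=0$.
Hence $x$ is a reduced norm of $B_1$ (\cite{MS}), and so a norm from a field that splits $B_1$.
Repeating the argument over that field with $B_2$, and so on, we get $x\in\Sigma$.

We reach this situation in three steps.
At any time we may multiply $x$ by an element of $\Sigma$, or pass to a cover attached to $x$, keeping the same notation.
Every point of $C$ is split.
So over the completion at any point there is a symmetric idempotent $e$ of reduced rank one, and $\Nrd(1+(a-1)e)=a$ for every scalar $a$.
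By Lemma \ref{lem:sym} and weak approximation, we can thus prescribe $x$ approximately at finitely many points of $C$.

\vskip2mm
\noindent{\bf Step 1.}
Choose an open set $U\subset C$ on which the $B_i$ are unramified and $(A,\s)$ extends to an Azumaya algebra with involution $\A$.
Arrange that $x=1$ outside $U$, and pass to a cover.
All points outside $U$ are now covered, so the $B_i$ are unramified on $C$.
They extend to a proper model of $C$ away from finitely many places of $k$.
By (F2) they are split over $K_w$ for all $w$ outside a finite set $S$.
It remains to make every point of $C_w$ covered, for $w\in S$.

\vskip2mm
\noindent{\bf Step 2.}
For $w\in S$, choose a symmetric idempotent $e_w\in A\otimes K_w$ of reduced rank one.
Let $T_w$ be the finite set of points of $U_w$ at which it is not a section of $\A$.
Arrange that $x$ is a unit on each $T_w$.
The fibres of $\A$ on $T_w$ are split.
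So weak approximation in $k$ gives a symmetric $s$ with $|x\Nrd(s)-1|_w<\e_w$ on $T_w$ for all $w\in S$.
Multiply $x$ by $\Nrd(s)$ and pass to a cover.
The points of $T_w$ are now covered as well.

\vskip2mm
\noindent{\bf Step 3.}
Arrange that $x$ is a unit outside $U$ and on each $T_w$, and choose a covered point $\infty$ away from these sets.
Write $x$ as a quotient of two elements of $R$ that do not vanish on these sets, and let $f$ be either of them.
We shall find an element of $\Sigma$ whose ratio with $f$ is arbitrarily close to $1$ at all non-covered points of $C_w$, for $w\in S$.
One more passage to a cover then finishes the proof.

Put $D=\Spec R/fR$, and let $\Lambda$ be a $\s$-stable $R$-order that agrees with $\A$ on $U$.
Apply Lemma \ref{lem:move} to the ideal of denominators of $e_w$.
We get $e_w=a_w/b_w$, where $a_w\in\Lambda\otimes k_w$, and $b_w\in R\otimes k_w$ equals $1$ on $D$ and has only covered zeros.

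The algebra $\A|_D$ is split.
So its symmetric idempotents of reduced rank one are the $k$-points of an open subset of a Weil restriction of projective space.
By weak approximation one of them, $\bar e$, is close to $e_w|_D$ for all $w\in S$.
Choose $b\in R$ and a symmetric $a\in\Lambda$ close to the $b_w$ and $a_w$, with $b\equiv1$ and $a\equiv\bar e$ modulo $f$.
Put $s=b+(f-1)a$.
Since $s\equiv1-\bar e$ modulo $f$, we have $\Nrd(s)\in fR$.
Both $\Nrd(s)/f$ and $b^n$ are close to $b_w^n$.
By (F1) and (F3), the element $\Nrd(s)/b^n$ of $\Sigma$ has the required property.
\end{proof}

\section{Divisor Classes.}
A \emph{model} of $K$ is an affine scheme $X$ with function field $K$, smooth over a ring of $S$-integers of $k$ in which $2$ is invertible.
We only use models over which $(A,\s)$ extends to an Azumaya algebra with involution $\A$.
For a prime divisor $v$ of $X$, the residue field $\kappa(v)$ is a global field.
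Let $e_v$ be the index of $\A(v)$, and call $v$ \emph{inert} if the centre of $\A(v)$ is a field.

A divisor $\sum n_vv$ is \emph{admissible} if $e_v$ divides $n_v$ for all $v$.
Its class is the element $(n_v/e_v)$ of $\bigoplus_{v\ \mathrm{inert}}\Z/2$.
The residue fields of a splitting field split $\A(v)$, so the elements of $\Sigma$ have admissible divisors.
Let $\Cl(A)$ be the quotient of $\bigoplus_{v\ \mathrm{inert}}\Z/2$ by the classes of these divisors.

\begin{thm}\label{thm:cl}
The group $\Cl(A)$ is finite.
\end{thm}

Two models differ in finitely many prime divisors, so the statement does not depend on $X$.
For a finite extension $L/K$, push-forward of divisors gives a map $\Cl(A_L)\to\Cl(A)$.
(A non-inert divisor above an inert one has even relative degree, and contributes an even multiple of $e_v$.)
This map is onto if $[L:K]$ is odd.
We may thus replace $k$ by the field of constants of $K$, and then by an extension of odd degree.
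So we assume that $C$ is smooth and geometrically connected, that $d$ is a power of $2$, and that the points at which $A$ ramifies are separable over $k$.
Let $\Delta\subset C$ be the set of those points.

We may also assume that $A$ is a division algebra.
Fix a covered point $\infty\notin\Delta$.
Fix an open set $U\subset C$ which omits $\infty$, $\Delta$ and at least one more point, and over which $\A$ is defined.
Let $\Lambda$ be a $\s$-stable sheaf of orders on $C$ extending $\A|_U$.

The first lemma is Minkowski's argument for the finiteness of class numbers.

\begin{lem}\label{lem:mink}
There is an $N$ such that $\Cl(A)$ is generated by the classes of vertical divisors and of split points of degree at most $N$.
\end{lem}

\begin{proof}
We work modulo vertical divisors.
Let $D=\sum m_Pe_PP$ be an effective admissible divisor on $U$.
At each $P$ in its support, choose a uniformizer $\pi_P$ and a symmetric idempotent $\epsilon_P$ of reduced rank $e_P$ in the completed order.
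Consider the symmetric sections $s$ of $\Lambda(j\infty)$ with
\begin{equation}\label{eq:ker}
s\,\epsilon_P\equiv0\pmod{\pi_P^{m_P}}\quad\text{for all such }P.
\end{equation}
If $s\ne0$, then the divisor of $\Nrd(s)$ on $U$ is $D+E$ with $E$ effective and admissible.
By Lemma \ref{lem:sym}, $D$ and $E$ have the same class.

The symmetric elements form a vector bundle of rank $\rho$, and \eqref{eq:ker} imposes at most $c\deg D$ linear conditions.
Here $(\rho,c)=(n(n+1)/2,\,n)$ in the orthogonal case and $(\rho,c)=(n^2,\,2n-1)$ in the unitary case.
By Riemann--Roch there is a non-zero $s$ with $\deg(j\infty)\le(c/\rho)\deg D+O(1)$.
Then
$$\deg E\le(nc/\rho-1)\deg D+O(1),$$
and $nc/\rho-1<1$.
Repeating this, we may assume that $\deg D$ is bounded.

Now take $j$ larger, but still bounded, so that the subsheaf defined by \eqref{eq:ker} is globally generated.
Let $s$ be a general section of it.
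The element $1-\epsilon_P+\pi_P^{m_P}\epsilon_P$ satisfies \eqref{eq:ker} at $P$, so $\Nrd(s)$ vanishes at $P$ to the exact order $m_Pe_P$.
The symmetric matrices of corank at least two have codimension at least three, so $s$ has corank at most one at the other points of $U$.
At a point of $E$, the kernel of $s$ is therefore an ideal of reduced dimension one, and the point is split.
\end{proof}

The next two lemmas produce fixed covers to which the relevant local points lift.
We write $\bD$ for the closure of $\Delta$ in a smooth projective model of $C$.

\begin{lem}\label{lem:flat}
Suppose $\Delta\ne\emptyset$.
There is an \'etale $K$-algebra $K^\flat$, with curve $C^\flat$, such that:
\begin{enumerate}
\item[(i)] over each factor of $K^\flat$, either $Z$ is a split quadratic algebra or $A$ is unramified at every point of the curve;
\item[(ii)] for almost all $w$, every split point of $C_w\setminus\Delta$ that specializes to $\bD$ lifts to $C^\flat$.
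\end{enumerate}
\end{lem}

\begin{proof}
Let $\pi\in K$ have a simple zero at each point of $\Delta$.

\vskip2mm
\noindent{\bf Case 1.} The involution is orthogonal.

Let $\delta\in K$ be a unit along $\Delta$ whose values give the residues of $A$.
Put
$$K^\flat=K(\sqrt\delta)\times K(\sqrt\pi)\times K(\sqrt{\delta\pi}).$$
Then (i) holds.
The class $[A]-(\delta,\pi)$ is unramified along $\Delta$.
So for almost all $w$, the value of $A$ at a point $Q$ as in (ii) is $(\delta(Q),\pi(Q))$, and $\delta(Q)$ is a unit.
As $Q$ is split, either $\delta(Q)$ is a square or $\pi(Q)$ has even valuation.
Hence one of $\delta(Q)$, $\pi(Q)$ and $\delta\pi(Q)$ is a square.

\vskip2mm
\noindent{\bf Case 2.} The involution is unitary.

Let $P\in\Delta$.
The corestriction of $[A]$ is zero, so the residue $\chi$ of $A$ above $P$ has trivial corestriction.
In particular $Z$ is unramified at $P$; let $Z(P)$ be its fibre.
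Suppose that $g\in\Gal(k(P)^{\rm sep}/k(P))$ acts non-trivially on $Z(P)$, and let $F_g$ be its fixed field.
The Galois group of $F_gZ(P)$ is generated by $g^2$ and is torsion-free, so this field has no $2$-torsion in its Brauer group.
Also $\chi(g^2)=(\mathrm{cor}\,\chi)(g)=0$.
Hence $F((\pi))$ splits $A$ for some finite subextension $F$ of $F_g$.
It follows that some finite splitting field has a point which is \'etale over $P$ and whose residue field is fixed by $g$.

By compactness, finitely many splitting fields serve for all $g$ and $P$.
Let $K^\flat$ be their product with $Z$.
Then (i) holds.
By considering Frobenius elements, we see that almost every closed point of $\bD$ has a point above it, on the model of $C^\flat$, which is \'etale with the same residue field.
This gives (ii).
\end{proof}

\begin{lem}\label{lem:lift}
Given $w$ and $N$, there are finitely many splitting fields of $A$ such that all but finitely many split points of $C_w$ of degree at most $N$ lift to one of their curves.
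\end{lem}

\begin{proof}
Suppose not.
The field $K$ has countably many finite extensions.
So there are distinct split points $Q_i\in U_w$ of degree at most $N$, only finitely many of which lift to any given splitting field.
Let $F_i$ be their residue fields, and let $F^*$ be a non-principal ultraproduct of the $F_i$.
Evaluation embeds $K$ in $F^*$, and $F^*$ splits $A$.
Let $F_0$ be the separable closure of $K$ in $F^*$.
It is enough to show that $F_0$ splits $A$.
For then a finite subextension of $F_0$ does, and infinitely many $Q_i$ lift to it.

In characteristic zero we may assume that all $F_i$ equal one field $F$.
In positive characteristic we may assume that they have the same maximal tame subextension $F$.
Let $F^a$ be the separable closure of $k$ in $F$.
We have maps of absolute Galois groups
$$\Gal(F^*)\longrightarrow\Gal(F_0)\longrightarrow\Gal(F^a),$$
and the first is onto.
The composite is an isomorphism in characteristic zero, and an isomorphism modulo wild inertia in positive characteristic.
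Hence the first map has trivial or pro-$p$ kernel, with $p$ odd.
So $\Br(Z\otimes F_0)\to\Br(Z\otimes F^*)$ is injective on $2$-primary torsion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cl}]
We treat the case $\Delta=\emptyset$ first, ignoring everything about $K^\flat$.
In the general case we may then assume, by Lemma \ref{lem:flat}(i), that the theorem holds over the factors of $K^\flat$.

Choose a finite set $S$ of places of $k$ containing the infinite places, the places above $2$, and a place $w_0$ that splits completely in $k'$.
All points of $C_{w_0}$ are covered, and we shall use strong approximation away from $w_0$.
Take $S$ so large that the following hold.
\begin{itemize}
\item The ring $\O_S$ of $S$-integers is principal, and $C$ extends to a smooth projective curve $\mathcal C$ over it.
The closures of the points of $C\setminus U$ are disjoint, and $\bD$ is \'etale over $\O_S$.
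The order $\Lambda$ extends to $\mathcal C$ and is Azumaya on the complement $X$ of these closures.
\item For $w\notin S$ we have $\e_w=1$, Lemma \ref{lem:flat}(ii) holds, and every point of $C_w$ that does not specialize to $\bD$ is split.
\item The normalization of $\mathcal C$ in $K^\flat$ is regular, and the reduced preimage of $\bD$ in it is the spectrum of a product $\O^\flat$ of principal ideal domains.
\end{itemize}
Let $K_1$ be the product of $k'K$ and the fields given by Lemma \ref{lem:lift} for $w\in S$, with $N$ as in Lemma \ref{lem:mink}.
Let $C_1$ be its curve.
Let $R_S\subset R$ be the ring of functions on $\mathcal C$ minus the closure of $\infty$, and let $R_S^\flat$ and $R_{1,S}$ be its integral closures in $K^\flat$ and $K_1$.

Let $\P$ be the set of split points of $C$, outside $\Delta$ and $\infty$, such that all points above them at places $w\in S$ lift to $C_1$.
It contains every covered point outside $\Delta$ and $\infty$.

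\vskip2mm
\noindent{\bf Step 1.} The classes of the points of $\P$ generate a subgroup of finite index in $\Cl(A)$.

By Lemmas \ref{lem:mink} and \ref{lem:lift}, we need only consider the fibre $v$ over a place $w\notin S$.
Choose a symmetric section $a$ of $\Lambda$ over $R_S$, with separable reduced characteristic polynomial and $v(\Nrd a)=e_v$.
Choose $h\in R_S$, with no vertical zeros, that vanishes at the points of $C\setminus U$ other than $\infty$.
Choose $c\in k$ with a large pole at $w$, integral at the other places outside $S$, and very small at the places of $S\setminus\{w_0\}$.
Put $s=1+c^2ha$.

Then $v(\Nrd s)=e_v+2n\,v(c)$ is an odd multiple of $e_v$.
Every other fibre meets the zero locus of $h$, where $s=1$, so $\Nrd(s)$ has no other vertical zero or pole.
Its horizontal zeros lie in $U$.
If $c$ avoids finitely many values, then $s$ has corank one at each of them, so they are split.
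At the places of $S\setminus\{w_0\}$ they are close to $\infty$, hence covered.
So they belong to $\P$, and the class of $e_vv$ is a sum of classes of points of $\P$.

\vskip2mm
\noindent{\bf Step 2.} Let $\X\subset K^\times$ be the group generated by the elements of $R_S$ whose divisor is a sum of closures of points of $\P$.
The divisors of $\X$ generate a subgroup of finite index in $\Cl(A)$.

Indeed, $\Pic(R_S)/2d$ is finite, since it embeds in $H^2(\Spec R_S,\mu_{2d})$.
So it suffices to consider an effective divisor $D$, supported on $\P$, whose Picard class is divisible by $2d$.
By Lemma \ref{lem:move}, every class in $d\Pic(R_S)$ is represented by an effective divisor whose horizontal components are covered and lie outside $\Delta$.
Its vertical components can be removed because $\O_S$ is principal.
Hence $D+2E$ is principal for some effective $E$ supported on $\P$.

\vskip2mm
\noindent{\bf Step 3.} Let $\Y$ be the group of all $x\in K^\times$ such that:
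\begin{enumerate}
\item[(a)] $x=1$ on $\Delta$;
\item[(b)] for $w\notin S$, $|x-1|_w<1$ at every non-split point of $C_w$;
\item[(c)] for $w\in S$, every zero or pole of $x$ on $C_w$ is split and lifts to $C_1$.
\end{enumerate}
If $\Delta=\emptyset$, then $\X\subset\Y$.
Otherwise we claim that $\X$ has a subgroup $\X_0$ of finite index with the following property.
For each $x\in\X_0\cap R_S$ there is a $y\in K^\flat$ with admissible divisor and $x/N(y)\in\Y$.

Let $z$ be a closed point of $\bD$.
The completed local ring $\widehat\O_z$ of $\mathcal C$ is a power series ring over a complete discrete valuation ring, in a variable that cuts out $\bD$.
For $x\in\X$, each component of the divisor of $x$ on $\Spec\widehat\O_z$ corresponds to a split point of $C_w\setminus\Delta$.
Fix once and for all a lift of each such point to $C^\flat$.
The lifted divisor is principal, since $R_S^\flat\otimes\widehat\O_z$ is regular and semilocal.
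Let $y_z$ be an equation for it; then $N(y_z)/x$ is a unit of $\widehat\O_z$.

The values of the $y_z$ along the reduced preimage $\Delta^\flat$ of $\Delta$ define a fractional ideal of $\O^\flat$.
Choose a generator $\eta(x)$ of it that is multiplicative in $x$.
Let $\nu$ be the map from units on $\Delta^\flat$ to units on $\Delta$ given by $\nu(y|_{\Delta^\flat})=N(y)|_\Delta$.
Then $\nu(\eta(x))/x|_\Delta$ is an $S$-unit.
Let $\X_0$ be the subgroup on which this $S$-unit has the form $u^{d[K^\flat:K]}$ and $\eta(x)$ is a $d$-th power at every $w\in S$.
It has finite index.

Let $x\in\X_0\cap R_S$ and put $\eta=\eta(x)u^{-d}$, so that $\nu(\eta)=x|_\Delta$.
Multiply each $y_z$ by a unit so that it restricts to $\eta$.
The unit $N(y_z)/x$ then equals $1$ on $\bD$.
For $w\in S$, Lemma \ref{lem:move} gives $y_w\in R_S^\flat\otimes k_w$ that restricts to $\eta$ and has all its zeros over covered points.
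By strong approximation there is a $y\in R_S^\flat$ such that
\begin{itemize}
\item $y$ restricts to $\eta$ on $\Delta^\flat$;
\item $y$ is close to $y_w$ for $w\in S\setminus\{w_0\}$;
\item $y\equiv y_z$ modulo a high power of the maximal ideal of $\widehat\O_z$, at each of the finitely many $z$ where $x$ is not a unit.
\end{itemize}

Conditions (a) and (c) hold for $x/N(y)$, since the zeros of $N(y)$ at places of $S$ are covered.
For (b), we need only consider points that specialize to some $z\in\bD$.
If $x$ is a unit at $z$, then $x/N(y)$ is a unit of $\widehat\O_z$ with residue $1$.
Otherwise, by Weierstrass preparation, $x/N(y)$ is such a unit times $p/p'$, where $p$ is the distinguished polynomial of $x$ and $p'$ is a polynomial as close to $p$ as we wish.
The zeros of $p$ are split, so by (F1) $|p|_w$ is bounded below on the non-split points.
This gives (b).

The same argument shows that $N(y)$ has no vertical zeros and that all its zeros on every $C_w$ are split.
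By (F2), the divisor of $y$ consists of split points, so it is admissible.

\vskip2mm
\noindent{\bf Step 4.} The group $\Sigma\cap\Y$ has finite index in $\Y$.

Put $D=C_1\times_C\Delta$.
For $w\in S$, let $G_w\subset K_w^\times$ be the group defined by (a) and (c).
Let $G_w'\subset G_w$ consist of the norms of functions $y$ on $C_{1,w}$ which equal $1$ on $D$ and whose zeros and poles lie over split points that lift to $C_1$.
We first show that $G_w/G_w'$ is finite.

Let $J$ be the group of line bundles on $\Spec(R_{1,S}\otimes k_w)$ with a trivialization on $D$.
The group $J/d^2J$ is finite, by the finiteness of \'etale cohomology over local fields.
Choose a lift of each point that lifts.
Lifting the divisor of $x$ gives a homomorphism $G_w\to J/d^2J$.
If $x$ is in the kernel, Lemma \ref{lem:move} gives a function $y$, equal to $1$ on $D$, whose divisor is the lifted divisor plus $dE$, with $E$ lying over covered points.
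Then $N(y)\in G'_w$.
The function $x/N(y)$ equals $1$ on $\Delta$, and its divisor on $\Spec(R\otimes k_w)$ is $d$ times a divisor supported on covered points.

Since $H^1(\Spec(R\otimes k_w),\mu_d)$ is finite, such functions fall into finitely many classes modulo the $d$-th powers $g^d$ among them with $g=1$ on $\Delta$.
Each such $g^d$ lies in $G_w'$, being the norm of $g$ from the factor $k'K$ of $K_1$.
So $G_w/G'_w$ is finite.

Now suppose that $x\in\Y$ lies in $G_w'$ for all $w\in S$.
By Lemma \ref{lem:move} we can write $x=N(y_w^+)/N(y_w^-)$, where the $y_w^\pm\in R_{1,S}\otimes k_w$ equal $1$ on $D$ and have their zeros over split points.
By strong approximation, choose $y^\pm\in R_{1,S}$ congruent to $1$ modulo the ideal of $\bD$ and close to $y_w^\pm$ for $w\in S\setminus\{w_0\}$.
Put $x'=xN(y^-)/N(y^+)$.
Then $|x'-1|_w<\e_w$ at every non-split point of every $C_w$.
For $w\in S$ this follows from (F1) and (F3), and for $w\notin S$ it follows from (b) and the congruence.

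By Lemma \ref{lem:cover}, all local points of the covers attached to $x'$ are split.
By (F2), $A$ is locally split over these covers.
Proposition \ref{prop:ls} and Lemma \ref{lem:cover} give $x'\in\Sigma$.
As $K_1$ is a product of splitting fields, $x\in\Sigma$.

\vskip2mm
We can now conclude.
By Step 4, the admissible divisors of elements of $\Y$ give a finite subgroup of $\Cl(A)$.
With Steps 1 and 2 this settles the case $\Delta=\emptyset$.
In general, every element of $\X_0$ can be moved into $\X_0\cap R_S$ by multiplying it by the square of an element of $\X_0$, which does not change its class.
By Step 3, this class lies in the sum of the finite subgroup above and the finite image of $\Cl(A_{K^\flat})$.
\end{proof}

\section{Hermitian Forms.}
Now $(A,\s)$ is of any type and any index.
Let $X$ be a model over which it extends.
We use the Gersten--Witt complex of \cite{BFP},
$$W(A,\s)\stackrel{\partial}{\longrightarrow}\bigoplus_vW(\A(v),\s)\stackrel{\partial}{\longrightarrow}\bigoplus_\p W(\A(\p),\s),$$
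where $\p$ runs over the closed points of $X$ and the maps are second residues.
(The terms are twisted by one-dimensional vector spaces, which will not matter.)
We denote its cohomology groups by $\H^0(A)$, $\H^1(A)$ and $\H^2(A)$.

\begin{thm}\label{thm:witt}
The unramified Witt group $\H^0(A)$ is finitely generated.
\end{thm}

Shrinking $X$ can only enlarge $\H^0(A)$.
We therefore assume that the real points of $X$ form a union of open intervals, a property which passes to finite \'etale covers.

Write $H^j(F)$ for $H^j(F,\Z/2)$ and $I(F)$ for the fundamental ideal of the Witt ring.
By the Milnor conjecture, $e_j:I^j(F)/I^{j+1}(F)\to H^j(F)$ is an isomorphism (\cite{OVV}); it commutes with transfers and residues.
In particular, the Gersten--Witt complex of quadratic forms is filtered with graded pieces
\begin{equation}\label{eq:BO}
H^j(K)\longrightarrow\bigoplus_vH^{j-1}(\kappa(v))\longrightarrow\bigoplus_\p H^{j-2}(\kappa(\p)).
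\end{equation}

\begin{lem}\label{lem:BO}
For $j\le3$ the complex \eqref{eq:BO} has finite cohomology.
\end{lem}

\begin{proof}
Its cohomology groups are the terms $E_2^{i,j}$ of the coniveau spectral sequence, which converges to the finite groups $H^*(X,\Z/2)$.
The only differentials are $E_2^{0,j}\to E_2^{2,j-1}$, so it suffices to consider $E_2^{2,j}$.
The group $E_2^{2,2}=CH_0(X)/2$ is finite by the theorem of Bloch and Kato--Saito (\cite{KS}).
The group $E_2^{2,3}$ is zero.
Indeed, take a curve $v$ that is regular at a given point $\p$, and a quaternion algebra over $\kappa(v)$ ramified only at $\p$ and at a finite place outside $X$.
\end{proof}

\begin{lem}\label{lem:sign}
Let $\Omega$ be a clopen set of orderings of $K$, each of which extends to a member of a family $\mathcal F$ of finite extensions.
For $j\ge2$, every continuous function with values in $2^j\Z$ and support in $\Omega$ is the signature of a sum of transfers of elements of $I^j(F)$, with $F\in\mathcal F$.
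\end{lem}

\begin{proof}
By compactness, $\Omega$ is a finite disjoint union of homeomorphic images of clopen sets of orderings of fields $F\in\mathcal F$.
So it suffices to find an element of $I^2(F)$ with signature $4$ on a given clopen set and $0$ elsewhere.
Such a set is a finite disjoint union of arcs, with algebraic end points, on the real curves of $F$.
For one arc, Witt's theorem gives a function $f$ that is negative exactly on that arc, and defined over a real number field $k''$ containing the constants of $F$.
Choose $c\in k''$ negative at the given real place of $k''$ only.
The transfer of $\langle1,-c\rangle\otimes\langle1,-f\rangle$ from $k''F$ to $F$ has the required signature.
\end{proof}

Until the proof of Theorem \ref{thm:witt}, we again assume that $\s$ is orthogonal or unitary and that the index of $A$ is a power of $2$.

\begin{lem}\label{lem:tors}
Let $F=K$ and $j\ge2$, or let $F=\kappa(v)$ and $j\ge1$.
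A class in $H^j(F)$ that vanishes over every real closure of $F$ is a sum of norms from fields that split $A$, respectively $\A(v)$.
\end{lem}

\begin{proof}
Such a class is killed by a power of $(-1)$.
By \cite[Theorem 3.3]{OVV} it lies in the ideal generated by the classes $(s)$, with $s$ a sum of squares.
So it is a sum of norms from the non-real fields $F(\sqrt{-s})$, and we may assume that $F$ is not real.
As in the proof of Proposition \ref{prop:ls}, it is enough to show that every class is a sum of norms from splitting fields of a given quaternion algebra $B$.

If $F$ is global, every element of $F^\times$ is a reduced norm of $B$.
If $F$ is two-dimensional, then $I^4(F)=0$.
Hence, given $a,b\in F^\times$, we can write $b=u-au'$ with $u,u'$ reduced norms of elements of $B$.
If $uu'\ne0$, then
$$(a)(b)=(a)(u)+(u'/u)(1-au'/u).$$
Otherwise $(a)(b)$ equals $(a)(u)$ or $(a)(u')$.
Each term is divisible by the class of a reduced norm, so it is a norm from a splitting field of $B$.
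\end{proof}

We recall the classification of hermitian forms over $\A(v)$, for $v$ inert (\cite[Chapter 10]{Sch}, \cite{BP1}, \cite{BP2}).
Put $\omega=1$ if $\s$ is orthogonal, and let $\omega\in H^1(K)$ be the class of $Z$ if $\s$ is unitary.
Let $V^1\subset W(\A(v))$ be the kernel of the rank $\rk$, taken over the underlying division algebra and modulo $2$.
A form in $V^1$ differs from a hyperbolic form by a symmetric automorphism $u$, and its \emph{discriminant} is $\omega\cdot(\Nrd u)$.
Let $V^2\subset V^1$ be the kernel of the discriminant.
In the orthogonal case, forms in $V^2$ have a Clifford invariant in $H^2(\kappa(v))/\langle[\A(v)]\rangle$, with kernel $V^3$.
The last of these groups ($V^2$ in the unitary case, $V^3$ in the orthogonal case) is detected by signatures.
These are divisible by $4$ and by $8$ respectively.

The invariants can be computed from quadratic forms.
Let $Y$ be the Severi--Brauer scheme of $\A$, or its Weil restriction to $X$ in the unitary case.
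Over the function field of a fibre of $Y$, Morita equivalence, followed by the trace form in the unitary case, turns hermitian forms into quadratic forms.
This is compatible with residues, and it takes the discriminant and the Clifford invariant to the invariants $e_1$ or $e_2$.
It loses nothing about these two invariants.
Indeed, the fibres of $Y$ are geometrically integral, and the kernel of the map on Brauer groups is generated by $[\A(v)]$ in the orthogonal case and by its corestriction, which is zero, in the unitary case.

For the rank we use the definition of $\partial$ by lattices.
If two forms $h,h'$ over $A$ differ by a symmetric automorphism $u$, then
\begin{equation}\label{eq:rank}
\rk\partial_vh'-\rk\partial_vh=v(\Nrd u)/e_v\pmod2 .
\end{equation}
The same formula holds for the second differential, with the order of vanishing at $\p$ on the right.

For a finite splitting field $L$, fix a form $h_L$ of reduced rank one over $A_L$.
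For $y\in L^\times$, the forms $\Tr_{L/K}(h_L)$ and $\Tr_{L/K}(yh_L)$ differ by an automorphism of reduced norm $N_{L/K}(y)$.
So \eqref{eq:rank} shows that $\Tr_{L/K}(qh_L)$ has residues of even rank if $q\in I^2(L)$.
Computing over $Y$, we obtain the following.
\begin{enumerate}
\item[($*$)] Let $q\in I^j(L)$, where $j=2,3$, or $j=4$ and $\s$ is orthogonal.
Then $\partial_v\Tr_{L/K}(qh_L)$ lies in $V^{j-1}$.
If $V^{j-1}$ is not the last group, its invariant is $\omega\cdot\partial_vN_{L/K}(e_j(q))$.
\end{enumerate}

\begin{prop}\label{prop:H12}
The groups $\H^1(A)$ and $\H^2(A)$ are finite.
\end{prop}

\begin{proof}
We begin with $\H^2$.
The group $W(\A(\p))$ is $0$ or $\Z/2$ in the unitary case.
In the orthogonal case it is $W(\kappa(\p))$, an extension of $\Z/2$ by $H^1(\kappa(\p))$.
The subgroups $H^1(\kappa(\p))$ consist of boundaries: apply Lemma \ref{lem:tors} to the quaternion algebra used in Lemma \ref{lem:BO}, and take transfers as in ($*$).

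By Lemma \ref{lem:tors} and \eqref{eq:rank}, $\H^2(A)$ is then a quotient of the group of zero-cycles modulo $2$ and modulo the divisors of totally positive functions on curves.
This group is $CH_0(X)/2$.
To see this, consider a real place of a field $\kappa(v)$; it is a real point of $X$ and divides an interval in two.
By Lemma \ref{lem:sign}, some $\beta\in H^2(K)$ is non-zero exactly at the orderings of one half.
The residues of $\beta$ are positive at all real places except the given one, and their divisors add up to zero modulo $2$.
So divisors of functions with arbitrary signs give no further relations.
By Lemma \ref{lem:BO}, $\H^2(A)$ is finite.

We turn to $\H^1$.
Let $r=(r_v)$ be a cycle.
In each step below we restrict $r$ to a subgroup of finite index containing the boundaries, and then subtract a boundary.

\vskip2mm
\noindent{\bf Step 1.} The rank.

By \eqref{eq:rank}, the class of the divisor of any element of $\Sigma$ is the family of ranks of a boundary.
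By Theorem \ref{thm:cl}, we may assume that all $r_v$ lie in $V^1$.

\vskip2mm
\noindent{\bf Step 2.} The discriminant.

The algebra $\A$ splits over the henselization of $X$ at any closed point.
So the discriminants of the $r_v$ form a cycle in \eqref{eq:BO}, with $j=2$ in the orthogonal case and $j=3$ in the unitary case.
By Lemma \ref{lem:BO} we may assume that this cycle is $\partial\zeta$.

In the orthogonal case put $\beta=\zeta$.
The discriminant of $r_v$ is positive at each real place that does not split $\A(v)$.
So $\beta$ has constant value on each real interval of $X$ on which $\A$ is not split.
Passing to a subgroup of finite index, we may assume that these values are zero.
By Lemmas \ref{lem:sign} and \ref{lem:tors}, $\beta$ is a sum of norms from splitting fields.

In the unitary case, $\zeta$ becomes unramified over $Z$.
By Lemma \ref{lem:BO} for $Z$, we may assume that it becomes zero, so that $\zeta=\omega\beta$ with $\beta\in H^2(K)$.
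Every ordering of $K$ extends either to $Z$ or to a splitting field, and $\omega$ kills the norms from $Z$.
By the same two lemmas, we may take $\beta$ to be a sum of norms from splitting fields.

In both cases, ($*$) gives a boundary with the same discriminants as $r$.
So we may assume that all $r_v$ lie in $V^2$.

\vskip2mm
\noindent{\bf Step 3.} The Clifford invariant, for $\s$ orthogonal.

Lift the Clifford invariants to classes $b_v\in H^2(\kappa(v))$, almost all zero.
They form a cycle in \eqref{eq:BO}, and we may assume that it is $\partial\zeta$ with $\zeta\in H^3(K)$.

An ordering whose real closure does not split $A$ extends to a finite extension $F$ over which $A$ has index $2$.
Let $h_F$ be a form of rank one over the quaternion algebra equivalent to $A_F$.
Over $F(Y)$ it becomes a binary quadratic form.
Its discriminant $\delta_F\in F^\times$ is the square of a pure quaternion, so it is negative at the orderings that do not split $A_F$.
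By Lemmas \ref{lem:sign} and \ref{lem:tors}, $\zeta$ is a sum of norms from splitting fields and of classes $N_{F/K}(e_2(q)\cdot(\delta_F))$ with $q\in I^2(F)$.

Terms of the first kind are realized by ($*$).
Those of the second kind are realized by $\Tr_{F/K}(qh_F)$: its residues have even rank by \eqref{eq:rank}, and their other invariants are computed over $Y$.
So we may assume that all $r_v$ lie in $V^3$.

\vskip2mm
\noindent{\bf Step 4.} The signatures.

Put $j=3$ in the unitary case and $j=4$ in the orthogonal case.
Consider a real point of $X$ at which $r$ has a non-zero signature.
The orderings of its interval extend to splitting fields, and the signature of $\Tr_{L/K}(qh_L)$ is a sum of signatures of $q$ with locally constant signs.
By Lemma \ref{lem:sign}, some sum of such forms, with $q\in I^j(L)$, has signature $2^j$ on one of the two half-intervals at this point and $0$ elsewhere.
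Its residues lie in $V^{j-1}$.
They have signature $\pm2^{j-1}$ at the given real point and $0$ at all others.
Hence $r$ is a boundary.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:witt}]
Extensions of odd degree are injective on Witt groups (\cite{BL}), so we may make them freely, shrinking $X$ as needed.
In particular we may assume that the index of $A$ is a power of $2$.
We use induction on this index, for all $K$ and all three types of involution together.

Suppose that $A$ is split.
The Witt group is zero in the symplectic case, and otherwise it embeds in $W(K)$, by Morita equivalence and the trace form.
The signature of an unramified quadratic form is constant on each real interval of $X$.
The forms with zero signatures are torsion, and $I^4(K)$ is torsion-free because $I^4(K(\sqrt{-1}))=0$.
By Lemma \ref{lem:BO}, the unramified forms with zero signatures are finite in number.
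This proves the theorem for split $A$.

Suppose that $A$ is not split.
Choose a separable maximal subfield of the underlying division algebra, defined over $K$ by a symmetric element in the unitary case.
Pass to the fixed field of a $2$-Sylow subgroup of the Galois group of its normal closure.
We get a quadratic extension $L=K(\sqrt a)$ such that $ZL$ is a field and $A_L$ has smaller index.
We may assume that $a$ is a unit on $X$.

We apply the octagon of Witt groups to $A\otimes(a,1)$, with the canonical involution on the split quaternion algebra $(a,1)$ and with its two standard generators.
The octagon is exact over fields and their \'etale algebras (\cite{F}), and it is compatible with the Gersten--Witt complexes (\cite[\S6]{BFP}).
So it is an exact sequence of complexes, in which terms for $A$ alternate with terms for $A_L$.
The involution on $A_L$ is $\s$ tensored with the identity or the conjugation of $L$.
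If $\s$ is of the first kind, the sequence reads
$$\mathrm{Sp}\to \mathrm U_L\to \mathrm O\to \mathrm O_L\to \mathrm O\to \mathrm U_L\to \mathrm{Sp}\to \mathrm{Sp}_L\to \mathrm{Sp},$$
where the letters indicate the type and the subscript indicates $A_L$.
If $\s$ is unitary, all terms are unitary.
In every case, the complex $\mathcal W$ of $(A,\s)$ lies in an exact sequence
$$\mathcal B'\stackrel{\rho'}{\longrightarrow}\mathcal W'\stackrel{\pi'}{\longrightarrow}\mathcal B\stackrel{\rho}{\longrightarrow}\mathcal W\stackrel{\pi}{\longrightarrow}\mathcal B'',$$
where $\mathcal B$, $\mathcal B'$ and $\mathcal B''$ belong to $A_L$, and neither $\mathcal B'$ nor $\mathcal W'$ is symplectic.

By induction, $H^0(\mathcal B)$ and $H^0(\mathcal B'')$ are finitely generated.
By Proposition \ref{prop:H12}, $H^1(\mathcal W')$ and $H^2(\mathcal B')$ are finite.
Let $h\in H^0(\mathcal W)$ satisfy $\pi(h)=0$.
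By exactness there are $g$, $r$ and $c$, of degrees $0$, $1$ and $2$, with
$$h=\rho(g),\qquad\partial g=\pi'(r),\qquad\partial r=\rho'(c).$$
On a subgroup of finite index of such triples, $c$ is a boundary $\partial r'$.
Replacing $r$ by $r-\rho'(r')$, we may assume that $r$ is a cycle.
On a further subgroup of finite index, $r$ is a boundary $\partial g'$.
Then $g-\pi'(g')$ lies in $H^0(\mathcal B)$ and maps to $h$.
So $\rho(H^0(\mathcal B))$ has finite index in the kernel of $H^0(\mathcal W)\to H^0(\mathcal B'')$, and $H^0(\mathcal W)$ is finitely generated.
\end{proof}

\begin{cor}\label{cor:forms}
Up to isometry, there are only finitely many unramified hermitian forms of a given rank over $(A,\s)$.
\end{cor}

\begin{proof}
A Witt class with zero signature at every ordering is torsion (\cite{LU}).
So finitely many signatures define a map on $\H^0(A)$ with finite kernel.
The signatures of a form are bounded in terms of its rank, and a form is determined by its rank and Witt class.
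\end{proof}

\section{Main Result.}
We can now prove the theorems of the introduction.

\begin{thm}\label{thm:main}
Let $K$ be a two-dimensional global field of characteristic $\ne 2$ and let $V$ be a divisorial set of places of $K$.
Up to $K$-isomorphism, only finitely many classical groups of a given rank over $K$ have good reduction at all $v\in V$.
\end{thm}

\begin{proof}
We may assume that $V$ is the set of prime divisors of a model $X$, which we shrink whenever convenient.
In type $A_n$ we take $n+1$ invertible on $X$.
It suffices to count adjoint groups of a fixed type.

Such a group comes from a central simple algebra $A$ of fixed degree, with an involution $\s$ of fixed type; for inner type $A_n$ there is no involution.
If it has good reduction at $v$, then $(A,\s)$ extends to an Azumaya algebra with involution over the completed valuation ring (\cite{CF}).
This holds in type $D_4$ as well, because a rational outer vertex of the Dynkin diagram extends to a section of the Dynkin scheme of the model.

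The centre $Z$ of $A$ is therefore unramified, which leaves finitely many choices for it.
By purity, $[A]$ lies in the Brauer group of the corresponding \'etale cover of $X$.
It is killed by $2$, or by $n+1$ in type $A_n$.
By the Kummer sequence and the finiteness of \'etale cohomology, there are finitely many choices for $A$.

Fix $A$, together with one involution $\s_0$ of the given type.
Shrink $X$ so that $(A,\s_0)$ extends to an Azumaya algebra with involution $\A$ and $\Pic(X)/2=0$.
Any other $\s$ is adjoint to a hermitian form $\langle s\rangle$ over $(A,\s_0)$, where $s\in A^\times$ is symmetric.
Suppose that $(A,\s)$ has an Azumaya model at $v$.
That model is a maximal order, so it is conjugate to the completion of $\A$.
On this completion, every involution of the given type is adjoint to $\langle u\rangle$ for a symmetric unit $u$.
Hence $\lambda_v\langle s\rangle$ has zero residue at $v$ for some $\lambda_v\in K_v^\times$, and we can take $\lambda_v=1$ for almost all $v$.

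Since $\Pic(X)/2=0$, there is a $\lambda\in K^\times$ with $v(\lambda)\equiv v(\lambda_v)$ modulo $2$ for all $v$.
The form $\langle\lambda s\rangle$ is then unramified, and its adjoint involution is $\s$.
By Corollary \ref{cor:forms}, there are finitely many such $\s$ up to isomorphism.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:genus}]
The complement of a finite subset of $V$ contains a divisorial set.
By \cite[Corollary 1.2]{CRR3}, all groups in $\gen_K(G)$ have good reduction outside one finite subset of $V$.
By \cite[Theorem 1.8]{CRR3}, the same is true of the groups $G'$ in (iii).
So (i) and (iii) follow from Theorem \ref{thm:main}.

For (ii), the twists of $G$ by the classes in one fibre are isomorphic over every $K_v$.
So they have good reduction outside one finite subset of $V$, and they fall into finitely many isomorphism classes.
Finally, the map $H^1(K,G)\to H^1(K,\mathrm{Aut}\,G)$ has finite fibres.
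\end{proof}

\begin{cor}\label{cor:exc}
Suppose that the characteristic of $K$ is not $2$ or $3$.
Consider the isotropic absolutely almost simple $K$-groups of exceptional type or of type $D_4$ whose anisotropic kernel is not of type $E_6$ or $E_7$.
Only finitely many of them have good reduction at all $v\in V$.
\end{cor}

\begin{proof}
A parabolic subgroup extends to any reductive model, by properness, and it has a Levi subgroup over the completed valuation ring.
So the semisimple anisotropic kernel also has good reduction.
By the tables of \cite{T}, its adjoint group is a product of Weil restrictions of classical groups from extensions of degree at most $3$.
These extensions, and the Galois action on the Dynkin diagram, are unramified on a model of $K$.
As $6$ is invertible in $K$, there are finitely many choices for them.
By Theorem \ref{thm:main} there are finitely many anisotropic kernels.
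By Tits' classification theorem \cite{T}, each kernel and Galois action belong to finitely many groups.
\end{proof}

\begin{rem}
We do not prove the conjectures of \cite{RR} in full.
Over two-dimensional global fields, our method does not reach the anisotropic exceptional and trialitarian groups, nor the groups with anisotropic kernel $E_6$ or $E_7$.
In higher dimension, even the case of quadratic forms depends on the finiteness of unramified cohomology, which is not known in general.
\end{rem}

\end{document}
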